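\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[Allen--Cahn solutions with conical blow-downs]{Uniqueness of blow-downs and symmetry for entire solutions of the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider entire solutions of the Allen--Cahn equation whose energy concentrates, along some sequence of large scales, on a multiplicity one minimal cone with an isolated singularity. We show that the cone does not depend on the sequence. If it is a cone over a product of two spheres $\mathbb S^p\times\mathbb S^q$, we show that a translate of the solution is $O(p+1)\times O(q+1)$-invariant. Neither the solution nor the cone is assumed to be stable. In $\R^4$ it follows that every solution with density at infinity below $\pi/2+\e$ is one-dimensional or $O(2)\times O(2)$-invariant.
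\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper contains a uniqueness theorem and a symmetry theorem for solutions of the Allen--Cahn equation
\begin{equation}\label{e:AC}
\Delta u=W'(u)\quad\text{in }\R^{n+1},\qquad W(u)=\tfrac14(1-u^2)^2,
\end{equation}
which resemble a minimal cone at large scales. Throughout, $n\ge3$, an \emph{entire solution} is a solution of \eqref{e:AC} with $|u|<1$, and $\Gamma=\{u=0\}$ is its nodal set. The simplest examples are the one-dimensional solutions $g(e\cdot x+c)$, where $|e|=1$ and $g(z)=\tanh(z/\sqrt2)$.

Put $e(u)=\frac12|\nabla u|^2+W(u)$ and $\sigma=\int_\R (g')^2$, and define
\[
\mu_R(E)=\frac1{\sigma R^n}\int_{RE}e(u),\qquad
\Theta(x,R)=\frac1{\sigma\omega_nR^n}\int_{B_R(x)}e(u).
\]
Modica \cite{Mo1,Mo2} proved that $\Theta(x,R)$ is nondecreasing in $R$. Its limit $\Theta(u)$ is the \emph{density at infinity}. When it is finite, the work of Hutchinson and Tonegawa \cite{HT} shows that every sequence $R_j\to\infty$ has a subsequence along which $\mu_{R_j}$ converges to the weight of a stationary integral cone. Such a limit is called a \emph{blow-down} of $u$. This compactness argument leaves two questions unanswered: whether different sequences can produce different cones, and how much the cone remembers about $u$.

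For a hyperplane of multiplicity one, both questions are answered by Wang \cite{Wa}: the solution is one-dimensional. Many solutions have singular blow-downs, however. Examples are the saddle solutions of Cabr\'e and Terra \cite{CT1,CT2}, the stable solutions of Pacard and Wei \cite{PW}, and the global minimizers of Liu, Wang and Wei \cite{LWW}. In each case the blow-down is a \emph{regular cone}, that is, the cone $\bC$ over a closed embedded minimal hypersurface of $\mathbb S^n$. We say that $\bC$ is a \emph{multiplicity one blow-down} of $u$ if $\mu_{R_j}\to\Hn\llcorner\bC$ for some $R_j\to\infty$.

Our first theorem answers the first question for all regular cones.

\begin{theorem}\label{t:unique}
Suppose that a regular cone $\bC$ is a multiplicity one blow-down of an entire solution $u$. Then $\mu_R\to\Hn\llcorner\bC$ as $R\to\infty$. Outside a compact set, $\Gamma$ is a smooth graph over $\bC$, and there are $\beta,K>0$ such that its points satisfy
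\[
\dist(x,\bC)\le K|x|(\log|x|)^{-\beta}.
\]
If $\bC$ is integrable through rotations (Definition \ref{d:int}), the right hand side can be replaced by $K|x|^{1-\beta}$.
\end{theorem}

For minimal submanifolds, the corresponding statement is due to Allard and Almgren \cite{AA} in the integrable case and to Simon \cite{Si} in general. For \eqref{e:AC}, uniqueness of a singular blow-down is known for particular solutions, such as the examples above and the solution of del Pino, Kowalczyk and Wei (see Farina \cite{Fa}). It is also taken as a hypothesis, for instance by Lee and Lee \cite{LL}. We know of no earlier result that covers arbitrary solutions and arbitrary regular cones. In two situations the hypothesis of Theorem \ref{t:unique} holds automatically.

\begin{corollary}\label{c:unique}
An entire solution has a unique blow-down if it is defined on $\R^4$ and $\Theta(u)<2$, or if it is defined on $\R^8$ and minimizes the energy on compact sets.
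\end{corollary}

Our second theorem concerns the quadratic cones
\[
\bC_{p,q}=\{(x',x'')\in\R^{p+1}\times\R^{q+1}:\ q|x'|^2=p|x''|^2\},\qquad p,q\ge1,\quad n=p+q+1 .
\]

\begin{theorem}\label{t:sym}
Suppose that $\bC_{p,q}$ is a multiplicity one blow-down of an entire solution $u$. Then there are $a\in\R^{n+1}$ and a choice of sign such that
\[
\pm u(a+x)=U(|x'|,|x''|).
\]
The function $U$ is strictly increasing in its first variable and strictly decreasing in its second, and $a$ is the only critical point of $u$. Moreover, $\dist(x,a+\bC_{p,q})\to0$ as $x\to\infty$ in $\Gamma$.
\end{theorem}

The closest earlier result is the uniqueness theorem of Lee and Sarnataro \cite{LS} for global minimizers asymptotic to the Simons cone. Theorem \ref{t:sym} assumes no minimality, no stability and no rate of approach. In particular it applies in dimensions $4\le n+1\le7$, where every $\bC_{p,q}$ is unstable and no minimizers asymptotic to it exist. For minimal hypersurfaces, the symmetry was proved by Simon and Solomon \cite{SS} for area-minimizing $\bC_{p,q}$ and by Mazet \cite{Ma} for all $p,q$.

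Mazet combined his theorem with the solution of the Willmore conjecture by Marques and Neves \cite{MN}. In the same way we obtain a statement with no hypothesis on the shape of $u$ at infinity.

\begin{corollary}\label{c:R4}
There is $\e>0$ such that every entire solution in $\R^4$ with $\Theta(u)<\pi/2+\e$ satisfies one of the following.
\begin{enumerate}
\item $\Theta(u)=1$ and $u$ is one-dimensional.
\item $\Theta(u)=\pi/2$ and, after a rigid motion, $u$ is $O(2)\times O(2)$-invariant.
\end{enumerate}
\end{corollary}

The saddle solution realizes the second alternative. Corollary \ref{c:saddle} below characterizes it as the only solution in that class which is congruent to its negative. We do not classify all the invariant solutions. For minimal hypersurfaces that last step is an ODE problem, whereas here it is a PDE in two variables. Multiplicity one is used throughout, and the monotonicity in Theorem \ref{t:sym} fails for the two-layer solutions of \cite{AKR}.

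\subsection{Outline of the proofs and relation to minimal surfaces}
Wherever the energy of $u$ is close to that of a regular cone, we show that $\Gamma$ is a single smooth sheet with mean curvature $H=O(|x|^{-2})$. Second order estimates of this kind originate in the work of Wang and Wei \cite{WW1,WW2}; see also \cite{CM,GMN}. We derive the form we need, in every dimension, by applying the maximum principle to $g^{-1}(u)$, a change of unknown familiar from \cite{ESS}. The error $H$ is summable over dyadic scales, so Simon's \L ojasiewicz inequality can be applied to the spherical sections of $\Gamma$. The area of $\Gamma$ is only almost monotone, and its excess over the cone has no evident sign. We therefore use a two-sided form of Simon's argument, as in \cite{CoM}. This proves Theorem \ref{t:unique}.

For Theorem \ref{t:sym} we follow Mazet \cite{Ma} in replacing foliations by moving planes. The planes need a center, and here the equation differs from the minimal surface equation. Translations are Jacobi fields of degree zero, and a source of size $|x|^{-2}$ is exactly resonant with them. The bound on $H$ would therefore allow the center of $\Gamma$ to drift like $\log|x|$. We exclude this by showing that $H=O(|x|^{-5/2})$ in a weak sense. The gain comes from the evenness of $g'$; see \cite[Section 5]{CM} for a related improvement on closed manifolds. After a translation, $\Gamma$ is then within $o(1)$ of the cone and its normal is within $o(1/|x|)$ of that of the cone. This is precisely the accuracy needed to move the planes.

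\subsection{Plan of the paper}
Section \ref{s:jacobi} collects facts about graphs over regular cones and computes the spectrum of $\bC_{p,q}$. Section \ref{s:layer} contains the estimates for a single transition layer. Theorem \ref{t:unique} and Corollary \ref{c:unique} are proved in Section \ref{s:unique}, and Theorem \ref{t:sym} and its consequences in Section \ref{s:sym}. The Appendix records two uses of the maximum principle.

\section{The Jacobi operator of a regular cone}\label{s:jacobi}

Let $\bC$ be a regular cone with link $\Sigma=\bC\cap\mathbb S^n$ and unit normal $\nu$. Put $L_\Sigma=-\Delta_\Sigma-|A_\Sigma|^2$, so that $L_\Sigma-(n-1)$ is the Jacobi operator of $\Sigma\subset\mathbb S^n$. We write $|\Sigma|$ for the area and $\|\cdot\|$ for the norm of $L^2(\Sigma)$.

\begin{definition}\label{d:int}
The cone $\bC$ is integrable through rotations if every solution of $L_\Sigma\phi=(n-1)\phi$ has the form $\phi(\theta)=M\theta\cdot\nu(\theta)$ with $M$ skew-symmetric.
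\end{definition}

\begin{lemma}\label{l:LS}
There are $\vartheta\in(0,\frac12]$ and $C$ such that every hypersurface $\Sigma'\subset\mathbb S^n$ which is a sufficiently $C^{2,1/2}$-small normal graph over $\Sigma$ satisfies
\begin{equation}\label{e:LS}
\big||\Sigma'|-|\Sigma|\big|^{1-\vartheta}\le C\|H_{\Sigma'}\|_{L^2(\Sigma')}.
\end{equation}
If $\bC$ is integrable through rotations, one can take $\vartheta=\frac12$.
\end{lemma}

\begin{proof}
The first assertion is \cite[Theorem 3]{Si}. We recall the standard proof of the second. By the implicit function theorem, after a small rotation the graph function $v$ of $\Sigma'$ is orthogonal to the kernel of $L_\Sigma-(n-1)$. Rotations change neither side of \eqref{e:LS}. Since $v$ is small in $C^2$, we have $\|H_{\Sigma'}\|_{L^2}\ge c\|v\|_{H^2}$. Since $\Sigma$ is minimal, $\big||\Sigma'|-|\Sigma|\big|\le C\|v\|_{H^1}^2$.
\end{proof}

\subsection{Graphs over the cone}
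Let $v(t,\theta)$ be a $C^2$-small function on $I\times\Sigma$, where $I$ is an interval. Its \emph{graph} is the hypersurface
\[
\{e^t(\theta\cos v+\nu(\theta)\sin v):\ (t,\theta)\in I\times\Sigma\}.
\]
Let $\Sigma_t\subset\mathbb S^n$ be its section at radius $e^t$, rescaled to the unit sphere. We write $\dot v=\partial_tv$ and $D=(\partial_t,\nabla^\Sigma)$. Let $H$ be the mean curvature of the graph, defined as the divergence of the unit normal close to $\nu$, and put $h=e^tH$.

The area element of the graph is $e^{nt}$ times a function of $(\theta,v,Dv)$. The first variation formula therefore gives a uniformly elliptic equation
\begin{equation}\label{e:div}
\Div\mathbf a(\theta,v,Dv)+b(\theta,v,Dv)=-J(\theta,v)\,h,
\end{equation}
where $\mathbf a$, $b$ and $J>0$ are smooth and independent of $t$. Linearizing at $v=0$,
\begin{equation}\label{e:lin}
h=-\big(\ddot v+n\dot v+(n-1)v-L_\Sigma v\big)+Q,\qquad
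|Q|\le C(|v|+|Dv|)(|v|+|Dv|+|D^2v|).
\end{equation}
Finally, $h$ is a smooth function of the $2$-jet of $v$, and it equals $H_{\Sigma_t}$ when $v$ is independent of $t$. Hence
\begin{equation}\label{e:slice}
|H_{\Sigma_t}|\le|h|+C(|\dot v|+|D\dot v|).
\end{equation}

\subsection{Spectrum of the quadratic cones}
The following computation is classical; see \cite{SS,Ma}.

\begin{lemma}\label{l:spec}
For $\bC=\bC_{p,q}$, the eigenvalues of $L_\Sigma$ below $n-1$ are $1-n$ and $0$. Their eigenspaces are the constants and $\{a\cdot\nu:a\in\R^{n+1}\}$, respectively. The cone is integrable through rotations.
\end{lemma}

\begin{proof}
Here $\Sigma$ is the product of spheres of dimensions $p,q$ and squared radii $\frac p{n-1},\frac q{n-1}$. We have $\nu=(\sqrt{q/p}\,x',-\sqrt{p/q}\,x'')$ and $|A_\Sigma|^2=n-1$. A product of spherical harmonics of degrees $k$ and $l$ has eigenvalue
\[
(n-1)\Big(\frac{k(k+p-1)}p+\frac{l(l+q-1)}q-1\Big).
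\]
This equals $1-n$ if $k=l=0$, zero if $k+l=1$, and $n-1$ if $k=l=1$. It exceeds $n-1$ otherwise. The eigenspace of $n-1$ is thus spanned by the functions $x_i'x_j''$, which are nonzero multiples of the normal components of the rotations in the $(x_i',x_j'')$-planes.
\end{proof}

\section{Solutions with a single transition layer}\label{s:layer}

We start with the known results on \eqref{e:AC} that we use.

\begin{theorem}\label{t:known}\leavevmode
\begin{enumerate}
\item[(a)] {\rm(\cite{Mo1,Mo2})} Every entire solution satisfies $|\nabla u|^2\le2W(u)$, and $\Theta(x,R)$ is nondecreasing in $R$.
\item[(b)] {\rm(\cite[Theorems 1 and 2]{HT})} Let $u_j$ be entire solutions and $R_j\to\infty$, and suppose that the corresponding measures $\mu_{R_j}$ are locally uniformly bounded. Along a subsequence they converge to the weight of a stationary integral $n$-varifold, and $u_j(R_j\,\cdot)$ converges in $L^1_{\rm loc}$, and locally uniformly off the support, to $\chi_E-\chi_{E^c}$ for some set $E$. The multiplicity is odd almost everywhere on $\partial^*E$ and even almost everywhere on the rest of the support. If the $u_j$ are minimizers, then $E$ minimizes perimeter and the limit is $\Hn\llcorner\partial^*E$.
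\item[(c)] {\rm(\cite[Section 11]{Wa})} There is $\tau_0=\tau_0(n)>0$ such that every entire solution with $\Theta(u)\le1+\tau_0$ has the form $g(e\cdot x+c)$.
\end{enumerate}
\end{theorem}

Let $d$ be the distance to $\Gamma$, given the sign of $u$. Where $d$ is smooth, $A$ denotes the second fundamental form of $\Gamma$, and $H=\Delta d|_\Gamma$. We set
\[
\psi=g^{-1}(u),\qquad\delta=1-|\nabla\psi|^2,\qquad\phi=u-g(d),\qquad s=\operatorname{sech}(d/\sqrt2).
\]
Thus $s^2=1-g(d)^2=\sqrt2\,g'(d)$, and $s^2$ changes by a factor less than $5$ over unit distances. Modica's inequality says that $\delta\ge0$. Since $g''=-\sqrt2gg'$, equation \eqref{e:AC} becomes
\begin{equation}\label{e:psi}
\Delta\psi=-\sqrt2\,u\,\delta .
\end{equation}
In particular $\nabla\psi$ is bounded in every $C^k(\R^{n+1})$ by elliptic regularity. Differentiating \eqref{e:psi} gives
\begin{equation}\label{e:delta}
\mathcal L\delta=-2|D^2\psi|^2,\qquad\text{where}\quad
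\mathcal L=\Delta-2\sqrt2\,u\,\nabla\psi\cdot\nabla-2(1-u^2)|\nabla\psi|^2 .
\end{equation}

Let $\e_0,\kappa_0>0$ be small dimensional constants, to be fixed in the next proof.

\begin{definition}
Let $0<\kappa\le\kappa_0$. An entire solution is $\kappa$-flat at $x_0\in\Gamma$ if, in the ball of radius $\kappa^{-1/2}$ about $x_0$, the function $d$ is smooth, $|D^2d|\le\kappa$ and $|\phi|\le\e_0$.
\end{definition}

Note that $\kappa$-flatness implies $\kappa'$-flatness for $\kappa\le\kappa'\le\kappa_0$.

\begin{proposition}\label{p:layer}
If $u$ is $\kappa$-flat at $x_0$, then in the ball of radius $\frac12\kappa^{-1/2}$ about $x_0$ we have, with $C=C(n)$,
\begin{align}
|\phi|+|\nabla\phi|&\le C\min\{\kappa(s+\kappa^2),\ \kappa^{3/2}\},\label{e:phi}\\
|\psi-d|+|\nabla(\psi-d)|&\le C\kappa^{3/2}s^{-2}\qquad\text{where }s^2\ge5\kappa,\label{e:psid}\\
|H|+|\nabla^\Gamma H|&\le C\kappa^2\qquad\text{on }\Gamma.\label{e:H}
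\end{align}
\end{proposition}

\begin{proof}
In each step we decrease the radius of the ball by $\frac1{10}\kappa^{-1/2}$ without further comment. Accordingly, the term $a'e^{-\gamma\rho}$ in Lemma \ref{l:mp} will be smaller than any power of $\kappa$.

\step1 We prove the first bound in \eqref{e:phi}.

We have $(\Delta-c)\phi=-g'(d)\Delta d$, where $|c-W''(g(d))|\le6\e_0$. For $z\ge0$ write $s=\operatorname{sech}(z/\sqrt2)$ and $w=gs+\frac14s^3$. Then $s/4\le w\le s$ and $|w'|\le Cw$. From $g'=s^2/\sqrt2$ and $s'=-gs/\sqrt2$ we compute
\[
w''-W''(g)w=-\tfrac32gs+\tfrac14\big(3g^2-\tfrac12\big)s^3\le-\tfrac12w .
\]
Let $V=w(d)+\kappa^2$ in $\{d>0\}$. Since $W''(g)=2-3s^2$, we obtain $(\Delta-c)V\le-\frac14V$ if $\e_0$ and $\kappa_0$ are small. Also $|g'(d)\Delta d|\le C\kappa V$, $\phi=0$ on $\Gamma$, and $|\phi|\le\kappa^{-2}V$. Lemma \ref{l:mp}, applied to $\pm\phi$, gives $|\phi|\le C\kappa(s+\kappa^2)$ in $\{d>0\}$. The other side is symmetric. The same bound follows for $\Delta\phi$, and hence for $\nabla\phi$.

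\step2 We show that $\delta+|D^2\psi|+|D^3\psi|\le C\kappa/s$ where $s^2\ge\kappa$.

Where $s^2\ge\kappa/5$ the ratio $\kappa/s$ is small, and Step 1 gives $1-u^2=s^2(1+O(\kappa/s))$. Since $\nabla\psi=\sqrt2\,\nabla u/(1-u^2)$, it follows that
\begin{equation}\label{e:first}
|\psi-d|+|\nabla(\psi-d)|+\delta\le C\kappa/s .
\end{equation}
Fix $x$ with $s(x)^2\ge\kappa$, and let $\ell$ be the first order Taylor polynomial of $d$ at $x$. Then $|\psi-\ell|\le C\kappa/s(x)$ in $B_1(x)$. As $|\nabla\ell|=1$, equation \eqref{e:psi} reads
\[
\Delta(\psi-\ell)=\sqrt2\,u\,(\nabla\psi+\nabla\ell)\cdot\nabla(\psi-\ell).
\]
The coefficients are bounded in every $C^k$, so interior estimates give the claim.

\step3 We prove that $\delta\le C\kappa^2s^{-3}$ in $\Omega=\{s^2>\kappa\}$, and deduce \eqref{e:H}.

Let $G=(1-u^2)^{-3/2}$, which is comparable to $s^{-3}$ in $\Omega$. We have $|\nabla G|\le3G$. Since $\delta\le\frac12$ in $\Omega$, a computation using \eqref{e:psi} gives
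\[
\mathcal LG=-\Big[(1-\delta)\Big(\tfrac32u^2+\tfrac12(1-u^2)\Big)+3u^2\delta\Big]G\le-\tfrac14G .
\]
By \eqref{e:delta} and Step 2, $\mathcal L\delta\ge-C\kappa^2G$ in $\Omega$. On $\partial\Omega$ we have $\delta\le C\kappa/s=C\kappa^2s^{-3}$, and $\delta\le G$ everywhere. Lemma \ref{l:mp} yields $\delta\le C\kappa^2G$.

In $\{|d|\le2\}$ the right hand side of \eqref{e:delta} is $O(\kappa^2)$ in $C^1$. Schauder estimates then show that $\delta$ is $O(\kappa^2)$ in $C^2(\{|d|\le1\})$. On $\Gamma$ we have $\Delta\psi=0$, so
\[
H=\Div\frac{\nabla\psi}{|\nabla\psi|}=\frac{\nabla\psi\cdot\nabla\delta}{2|\nabla\psi|^3},
\]
and \eqref{e:H} follows.

\step4 We prove \eqref{e:psid} and the second bound in \eqref{e:phi}.

By \eqref{e:first} and Step 3,
\[
\nabla\psi\cdot\nabla d=1-\tfrac12\delta-\tfrac12|\nabla(\psi-d)|^2=1+O(\kappa^2s^{-3})\quad\text{in }\Omega .
\]
Integrate along the normal segments from $\Gamma$, which have length $O(|\log\kappa|)$. This gives $|\psi-d|\le C\kappa^2s^{-3}$ in $\Omega$. We also know that $|D^2(\psi-d)|\le C\kappa/s$. At a point with $s^2\ge5\kappa$, interpolation on the ball of radius $\kappa^{1/2}/s\le1$ gives \eqref{e:psid}. At such a point
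\[
|\phi|+|\nabla\phi|\le Cs^2\big(|\psi-d|+|\nabla(\psi-d)|\big)\le C\kappa^{3/2}.
\]
Where $s^2\le5\kappa$, this bound is contained in Step 1.
\end{proof}

The next lemma improves \eqref{e:H} for test functions that vary on the scale $1/\kappa$.

\begin{lemma}\label{l:weak}
Let $\zeta\in C^1_c(\Gamma)$, and suppose that $u$ is $\kappa$-flat at every point of the support of $\zeta$. Then
\[
\Big|\int_\Gamma H\zeta\Big|\le C\kappa^{3/2}\int_\Gamma\big(|\nabla^\Gamma\zeta|+\kappa|\zeta|\big).
\]
\end{lemma}

\begin{proof}
The tensor $T=e(u)I-\nabla u\otimes\nabla u$ is divergence free. Write $T=T_0+T_1$, where $T_0=g'(d)^2(I-\nabla d\otimes\nabla d)$ is the corresponding tensor for $g(d)$. By \eqref{e:phi},
\[
|T_1|\le Cs^2(|\phi|+|\nabla\phi|)+C(|\phi|+|\nabla\phi|)^2\le C(\kappa^{3/2}s^2+\kappa^6).
\]
Let $l=\kappa^{-1/4}$. Choose an even cutoff $\chi$ supported in $(-l,l)$, equal to $1$ on $[-l/2,l/2]$, with $|\chi'|\le1$. Let $\pi$ be the nearest point projection onto $\Gamma$, and put $X=\chi(d)(\zeta\circ\pi)\nabla d$. Then
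\[
|\nabla X|\le C\big(|\nabla^\Gamma\zeta|+\kappa|\zeta|\big)\circ\pi+|\chi'(d)|\,|\zeta\circ\pi| ,
\]
and $|T_1|\le C\kappa^6$ where $\chi'(d)\neq0$. Hence $|\int T_1:\nabla X|$ is bounded by the right hand side of the asserted inequality.

Next, $T_0:\nabla X=g'(d)^2\chi(d)(\zeta\circ\pi)\Delta d$. In normal coordinates $(y,z)\in\Gamma\times(-l,l)$ the volume element is $j=\det(I+zA)$, and
\[
j\,\Delta d=\partial_zj=H+(H^2-|A|^2)z+O(\kappa^3z^2).
\]
The term linear in $z$ integrates to zero against the even function $(g')^2\chi$. Therefore
\[
\int T_0:\nabla X=\Big(\int_\R(g')^2\chi\Big)\int_\Gamma H\zeta+O\Big(\kappa^3\int_\Gamma|\zeta|\Big).
\]
The lemma follows from $\int T:\nabla X=0$.
\end{proof}

Flatness follows from a density bound. The point selection below is the usual one; compare \cite[Section 11]{GMN}.

\begin{proposition}\label{p:curv}
There are $\tau,\rho_0,C>0$, depending only on $n$, with the following property. Suppose that $x_0\in\Gamma$, $\rho\ge\rho_0$, and $\Theta(x,\rho)\le1+\tau$ for all $x\in B_\rho(x_0)$. Then $u$ is $(C/\rho)$-flat at $x_0$, and in $B_{\rho/C}(x_0)$ the set $\Gamma$ is a single graph over $T_{x_0}\Gamma$ with $|A|\le C/\rho$.
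\end{proposition}

\begin{proof}
Take $\tau\le\min\{\tau_0,\frac1{10}\}$ so small that a complete minimal hypersurface whose area ratios about one of its points are at most $1+2\tau$ is a hyperplane. This is possible by Allard's theorem \cite{Al}. It suffices to prove the conclusion, with some $C$, along a subsequence of any sequence of solutions with $\rho\to\infty$. We omit the index.

\step1 We describe $u$ at unit scale.

By Theorem \ref{t:known}(a) and (c), any smooth limit of translates of $u$ by points of $B_\rho(x_0)$ is $\pm1$ or one-dimensional. Hence, uniformly in this ball, $\phi\to0$, $\Gamma$ is smooth, and $|A|\to0$. Moreover, for fixed $K$, the normal exponential map of $\Gamma\cap B_\rho(x_0)$ is eventually injective up to distance $K$. Its Jacobian tends to $1$, and the energy on each normal segment tends to $\int_{-K}^K(g')^2$. Taking $K$ large and using monotonicity, we find $r_0$ such that eventually
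\begin{equation}\label{e:area}
\Hn(\Gamma\cap B_r(y))\le(1+2\tau)\omega_nr^n\qquad\text{for }y\in B_{\rho/2}(x_0),\quad r_0\le r\le\rho/4 .
\end{equation}

\step2 We show that a curvature bound implies flatness.

Suppose that $y\in\Gamma\cap B_{\rho/2}(x_0)$ and $|A|\le\kappa$ on $\Gamma\cap B_{1/\kappa}(y)$, where $4/\rho\le\kappa\to0$. Let $r=\eta/\kappa$, with $\eta$ a small dimensional constant. Each component of $\Gamma\cap B_r(y)$ that meets $B_{\eta r}(y)$ is a graph of slope $O(\eta)$ and has area at least $\frac34\omega_nr^n$. By \eqref{e:area} there is only one such component. Thus $d$ is smooth with $|D^2d|\le C\kappa$ in $B_{\eta r/4}(y)$, and $u$ is $C\kappa$-flat at $y$.

\step3 We prove the curvature bound.

Let $y$ maximize $|A|(y)(\rho/2-|y-x_0|)$ over $\Gamma\cap\overline{B_{\rho/2}(x_0)}$. If the maximum stays bounded along a subsequence, Step 2 at $x_0$ finishes the proof. Otherwise put $\kappa=|A|(y)$. Then $\kappa\to0$, and $|A|\le2\kappa$ in balls $B_{L/\kappa}(y)\subset B_{\rho/2}(x_0)$ with $L\to\infty$.

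By Step 2 and \eqref{e:H}, the hypersurfaces $\kappa(\Gamma-y)$ are, on compact sets, locally single graphs of uniform size. Their mean curvatures are $O(\kappa)$ and have bounded gradients. By Schauder estimates a subsequence converges in $C^2_{\rm loc}$ to a complete minimal hypersurface with $|A|(0)=1$. Its area ratios about $0$ are at most $1+2\tau$ by \eqref{e:area}, which contradicts the choice of $\tau$.
\end{proof}

\begin{corollary}\label{c:smooth}
Suppose that $\mu_{R_j}\to\Hn\llcorner\bC$, where $R_j\to\infty$ and $\bC$ is a regular cone. On each compact annulus $\mathcal A$ centered at $0$, the sets $R_j^{-1}\Gamma$ are eventually single graphs over $\bC$ and converge to $\bC$ in $C^{2,1/2}$. For large $j$, the solution is $(C/|x|)$-flat at each $x\in\Gamma\cap R_j\mathcal A$. The constant $C$ can be chosen uniformly for cones whose links lie in a small $C^2$ neighborhood of a given one.
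\end{corollary}

\begin{proof}
Choose $r>0$ such that $\Hn(\bC\cap\overline{B_r(x)})\le(1+\tau/2)\omega_nr^n$ for all $x$ within distance $2r$ of $\mathcal A$. This choice is uniform for nearby links. For large $j$ we then have $\Theta(R_jx,rR_j)\le1+\tau$ at all such $x$, so Proposition \ref{p:curv} applies with $\rho=rR_j$.

By Theorem \ref{t:known}(b), $u(R_j\,\cdot)$ tends to $\pm1$ off $\bC$, with opposite signs on the two sides. Hence $R_j^{-1}\Gamma\to\bC$ locally in the Hausdorff sense. By Proposition \ref{p:curv}, \eqref{e:H} and Schauder estimates, these sets are locally single graphs of uniform size, bounded in $C^{2,3/4}$. The convergence follows.
\end{proof}

\section{Convergence to regular cones: Proof of Theorem \ref{t:unique}}\label{s:unique}

Let $u$ and $\bC$ be as in Theorem \ref{t:unique}. By monotonicity, $\Theta(u)$ is finite and is the density of every blow-down. Fix a metric for weak convergence on the set of measures with $\mu(B_r)\le\Theta(u)\omega_nr^n$ for all $r$. Given $\eta>0$, call a time $T$ \emph{good} if $\mu_{e^T}$ is within distance $\eta$ of $\Hn\llcorner\bC$.

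\begin{lemma}\label{l:good}
For every small $\e>0$ there are $\eta,t_0,C$ such that the following holds for all good $T\ge t_0$. In $\{e^{T-5}\le|x|\le e^{T+5}\}$, the set $\Gamma$ is the graph of a function $v$ with $\|v\|_{C^{2,1/2}}\le\e$, the solution is $(C/|x|)$-flat at each $x\in\Gamma$, and
\begin{equation}\label{e:h}
|h|\le Ce^{-t},\qquad|Dh|\le C .
\end{equation}
As $T\to\infty$ through good times, $\dot v\to0$ and $|\Sigma_t|\to|\Sigma|$ uniformly for $|t-T|\le5$.
\end{lemma}

\begin{proof}
By Allard's theorem, if $\eta$ is small, every blow-down within distance $\eta$ of $\Hn\llcorner\bC$ is a regular cone of multiplicity one whose link is a graph over $\Sigma$ of $C^{2,1/2}$ norm at most $\e/2$. This link has area $|\Sigma|$, because all blow-downs have the same density. Every sequence of good times tending to infinity subconverges to such a cone. The lemma now follows from Corollary \ref{c:smooth} and \eqref{e:H}.
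\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Fix $\e$ so small that Lemma \ref{l:LS} and \eqref{e:div}--\eqref{e:slice} apply. Let $[t_1,t_2]$ be an interval of good times with $t_1$ large. In Steps 1 and 2 we work on $[t_1,t_2+4]$, and the constants do not depend on $t_1,t_2$.

\step1 We construct an increasing function that satisfies a \L ojasiewicz inequality.

Let $r=|x|$, let $\nu_\Gamma$ be the unit normal of $\Gamma$, and define
\[
E(t)=e^{-(n-1)t}\int_{\Gamma\cap\partial B_{e^t}}|\nabla^\Gamma r| .
\]
The divergence theorem on $\Gamma$, applied to $x/r^n$, gives
\[
E(t')-E(t)=\int_{\Gamma\cap\{e^t<r<e^{t'}\}}\Big(\frac{n(x\cdot\nu_\Gamma)^2}{r^{n+2}}-\frac{H\,x\cdot\nu_\Gamma}{r^n}\Big).
\]
The quantity $|x\cdot\nu_\Gamma|/r$ is comparable to $|\dot v|$. Hence $E(t)=|\Sigma_t|+O(\|\dot v(t)\|^2)$, and by \eqref{e:h} we have $E'\ge c\|\dot v\|^2-C_0e^{-t}$. Put $F(t)=E(t)-|\Sigma|-(C_0+1)e^{-t}$. Then
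\begin{equation}\label{e:mono}
F'\ge c\big(\|\dot v\|^2+e^{-t}\big).
\end{equation}
By Lemma \ref{l:good}, $\sup|F|\to0$ as $t_1\to\infty$, uniformly in $t_2$. In particular we may assume $|F|\le\frac12$.

Suppose that $[t-2,t+2]\subset[t_1,t_2+4]$, and put $P(t)=F(t+2)-F(t-2)$. Differentiating \eqref{e:div} in $t$, we see that $\dot v$ solves a linear elliptic equation in divergence form, with bounded coefficients and right hand side $-\partial_t(Jh)$. The energy estimate, \eqref{e:h} and \eqref{e:mono} give
\[
\int_{t-1}^{t+1}\|D\dot v\|^2\le C\int_{t-2}^{t+2}\big(\|\dot v\|^2+\|h\|^2\big)\le CP(t).
\]
Since $2-2\vartheta\ge1$, inequalities \eqref{e:LS} and \eqref{e:slice} imply
\[
|F(t)|^{2-2\vartheta}\le C\big(\|\dot v(t)\|^2+\|D\dot v(t)\|^2+e^{-t}\big).
\]
Integrating, we find a point of $[t-1,t+1]$ at which $|F|^{2-2\vartheta}\le CP(t)$. The oscillation of $F$ on $[t-2,t+2]$ is $P(t)\le1$, so
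\begin{equation}\label{e:key}
\max_{[t-2,t+2]}|F|^{1-\vartheta}\le CP(t)^{1/2}.
\end{equation}

\step2 We bound the length of the curve $t\mapsto v(t)$.

Let $\Phi(y)=\operatorname{sign}(y)|y|^\vartheta$. On $[-M,M]$ we have $\Phi'\ge\vartheta M^{\vartheta-1}$. Thus \eqref{e:key}, \eqref{e:mono} and the Cauchy--Schwarz inequality give
\[
\Phi(F(t+2))-\Phi(F(t-2))\ge cP(t)^{1/2}\ge c\int_{t-2}^{t+2}\|\dot v\| .
\]
Summing over consecutive intervals of length $4$, we obtain
\begin{equation}\label{e:length}
\int_{t_1}^{t_2}\|\dot v\|\le C\max_{[t_1,t_2+4]}|F|^\vartheta .
\end{equation}

\step3 We prove that the blow-down is unique.

Let $T_j=\log R_j$, where $\mu_{R_j}\to\Hn\llcorner\bC$. Then $\|v(T_j)\|\to0$. Suppose that there are arbitrarily large times that are not good. For large $j$, let $[T_j,T_j']$ be the maximal interval of good times starting at $T_j$. By continuity, $\mu_{e^{T_j'}}$ is at distance exactly $\eta$ from $\Hn\llcorner\bC$. A subsequence of these measures therefore converges to a multiplicity one regular cone different from $\bC$, whose link is $\lim\Sigma_{T_j'}$ by Corollary \ref{c:smooth}. But \eqref{e:length} gives $\|v(T_j')\|\to0$, a contradiction.

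So all large times are good. Now \eqref{e:length} shows that $\|v(t)\|\to0$, and hence every blow-down is $\Hn\llcorner\bC$.

\step4 We obtain the rates.

The function $F$ increases to $0$. By \eqref{e:key}, the numbers $y_k=|F(t_1+4k)|$ satisfy $y_k^{2-2\vartheta}\le C(y_k-y_{k+1})$. If $\vartheta=\frac12$, they decay geometrically. If $\vartheta<\frac12$, then $y_{k+1}^{2\vartheta-1}-y_k^{2\vartheta-1}\ge c$, so they decay like a negative power of $k$. By \eqref{e:length} we have $\|v(t)\|\le C|F(t)|^\vartheta$.

Since $h=0$ for $v=0$, we may regard \eqref{e:div} as a linear equation for $v$ with $C^{0,1/2}$ coefficients. By \eqref{e:h}, its right hand side is $O(e^{-t/2})$ in $C^{0,1/2}$. Schauder estimates give $\|v\|_{C^2([t,t+1]\times\Sigma)}\le Ct^{-\beta}$ for some $\beta>0$. In the integrable case they give
\begin{equation}\label{e:power}
\|v\|_{C^2([t,t+1]\times\Sigma)}\le Ce^{-\beta t}\qquad\text{for some }\beta\in(0,\tfrac12].
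\end{equation}
Since $\dist(x,\bC)\le|x||v|$ on $\Gamma$, the theorem follows.
\end{proof}

For the corollaries we need the following well-known observation. Let $\mathcal V$ be the class of all limit varifolds arising as in Theorem \ref{t:known}(b). By a diagonal argument, $\mathcal V$ is closed under translations, dilations and limits.

\begin{lemma}\label{l:R4}
A nonzero cone in $\R^4$ that belongs to $\mathcal V$ and has density less than $2$ is a regular cone of multiplicity one.
\end{lemma}

\begin{proof}
All iterated tangent cones belong to $\mathcal V$ and have density less than $2$. One that is invariant under a $2$-plane of translations is either a hyperplane or three half-hyperplanes of multiplicity one. In the second case $\chi_E-\chi_{E^c}$ would change sign across each of the three sheets, which is impossible.

A tangent cone at a nonzero point has the form $\bC'\times\R$ with $\bC'\subset\R^3$. By the above and Allard's theorem, $\bC'$ is smooth away from $0$. Its link is a disjoint union of great circles, so $\bC'$ is a plane. Allard's theorem now gives the lemma.
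\end{proof}

\begin{proof}[Proof of Corollary \ref{c:unique}]
In $\R^4$, combine Lemma \ref{l:R4} with Theorem \ref{t:unique}. A minimizer in $\R^8$ has $\Theta(u)<\infty$, by comparison in $B_R$ with a function equal to $1$ in $B_{R-1}$. By Theorem \ref{t:known}(b), any blow-down is the boundary of a perimeter-minimizing cone, with multiplicity one. In $\R^8$ such a cone is smooth away from the origin \cite[Section 37]{Si2}, so Theorem \ref{t:unique} applies.
\end{proof}

\section{Symmetry of solutions asymptotic to quadratic cones: Proof of Theorem \ref{t:sym}}\label{s:sym}

Let $u$ be as in Theorem \ref{t:sym}. The signed distance to $\bC=\bC_{p,q}$ is
\[
d_\bC(x)=a_1|x'|-a_2|x''|,\qquad a_1=\sqrt{\tfrac q{p+q}},\quad a_2=\sqrt{\tfrac p{p+q}} .
\]
Changing the sign of $u$ if necessary, we assume that $u(R\,\cdot)\to1$ in $\{d_\bC>0\}$, and we take $\nu=\nabla d_\bC$. By Lemma \ref{l:spec} and Section \ref{s:unique}, estimate \eqref{e:power} holds, and $u$ is $(C/|x|)$-flat at every $x\in\Gamma$ outside a compact set. We first find the center of symmetry.

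\begin{lemma}\label{l:center}
Let $f=e^tv$. There is $a\in\R^{n+1}$ such that $\|f-a\cdot\nu\|_{C^1([t,t+1]\times\Sigma)}\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{e:lin},
\begin{equation}\label{e:f}
\ddot f+(n-2)\dot f-L_\Sigma f=\Psi,\qquad\Psi=-e^{2t}H+e^tQ .
\end{equation}
Here $e^{2t}H$ is bounded by \eqref{e:h}, and $|e^tQ|\le Ce^{-\beta t}(|f|+|Df|)$ by \eqref{e:power}. Treating $e^tQ$ as a lower order term, we get from $L^p$ estimates
\begin{equation}\label{e:C1}
\|f\|_{C^{1,1/2}([t-1,t+1]\times\Sigma)}\le C\Big(1+\sup_{|t'-t|\le2}\|f(t')\|\Big).
\end{equation}
Using Lemma \ref{l:spec}, write $f=f_-+f_0+f_+$, corresponding to the eigenvalue $1-n$, the eigenvalue $0$, and the eigenvalues $\ge n-1$.

\step1 We show that $\|f\|=O(e^{\beta t/2})$, and that $\|f_\pm\|$ and $\|\dot f_0\|$ are bounded.

Suppose that $\|f\|=O(e^{mt})$ with $0<m<1$, and let $m'\in[0,1)$ satisfy $m'\ge m-\beta$. By \eqref{e:C1}, $\Psi=O(e^{m't})$. We estimate the three components.

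The function $f_-$ solves $\ddot y+(n-2)\dot y+(n-1)y=O(e^{m't})$. Since $n\ge3$, both characteristic roots have negative real part, so $f_-=O(e^{m't})$.

Wherever $y=\|f_+\|$ is positive, it satisfies $\ddot y+(n-2)\dot y-(n-1)y\ge-Ce^{m't}$. The characteristic roots are now $1$ and $1-n$, and $y=o(e^t)$. Comparing $y$ with $Ke^{m't}+\e e^t$, for $K$ large, and letting $\e\to0$, we get $y=O(e^{m't})$.

Finally, $\ddot f_0+(n-2)\dot f_0=O(e^{m't})$ gives $\dot f_0=O(e^{m't})$.

If $m'>0$, we conclude that $\|f\|=O(e^{m't})$. Starting from $m=1-\beta$, we reach $m=\beta/2$ in finitely many steps. One more application, with $m'=0$, gives the claim.

\step2 We show that $f_0$ does not drift.

Fix $\xi\in C_c^1(\R\times\Sigma)$. Apply Lemma \ref{l:weak} with $\zeta=e^{(2-n)t}\xi(t-T,\theta)$ and $\kappa=C_\xi e^{-T}$. The right hand side of that lemma is $O(e^{-T/2})$. The area element of $\Gamma$ is $e^{nt}(1+O(e^{-\beta t}))$ and $e^{2t}H$ is bounded. Also $e^tQ=O(e^{-\beta t/2})$ by Step 1. Therefore
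\begin{equation}\label{e:weak}
\iint\Psi(t,\theta)\,\xi(t-T,\theta)\,d\theta\,dt=O(e^{-\beta T/2}).
\end{equation}
Let $\bar f_0$ be the convolution of $f_0$ in $t$ with a fixed smooth, compactly supported kernel of integral one. By \eqref{e:weak}, $\bar f_0''+(n-2)\bar f_0'=O(e^{-\beta t/2})$. So $\bar f_0'$ decays exponentially, and $\bar f_0$ converges to an element $a\cdot\nu$ of $\ker L_\Sigma$. Since $\dot f_0$ is bounded, so is $f_0-\bar f_0$. Thus $\|f\|$ is bounded.

\step3 We pass to the limit.

By \eqref{e:C1}, every sequence of translates $f(T_j+\cdot,\cdot)$ with $T_j\to\infty$ subconverges in $C^1_{\rm loc}(\R\times\Sigma)$. By \eqref{e:weak}, the limit is a bounded solution of \eqref{e:f} with $\Psi=0$. For every nonzero eigenvalue of $L_\Sigma$, both characteristic roots have nonzero real part. For the eigenvalue zero they are $0$ and $2-n$. Hence the limit is independent of $t$ and lies in $\ker L_\Sigma$. By Step 2 it equals $a\cdot\nu$.
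\end{proof}

On $\Gamma$ we have $d_\bC=e^t\sin v$ and $\nabla d_\bC=\nu(\theta)$. Lemma \ref{l:center} therefore gives
\[
d_\bC(x-a)=d_\bC(x)-a\cdot\nu+O(1/|x|)\to0\qquad\text{as }x\to\infty\text{ in }\Gamma.
\]
The solution $u(a+\cdot)$ has the same blow-down as $u$, and the vector that Lemma \ref{l:center} assigns to it must be zero. From now on we replace $u$ by this translate, so that $f\to0$ in $C^1$.

\begin{lemma}\label{l:slab}
For each $K>0$, as $x\to\infty$ in $\{|d_\bC|\le K\}$,
\[
\psi-d_\bC=o(1),\qquad\nabla(\psi-d_\bC)=o(1/|x|).
\]
Moreover, $u\to\pm1$ uniformly as $d_\bC\to\pm\infty$. In particular $u-g(d_\bC)\to0$ at infinity.
\end{lemma}

\begin{proof}
On $\Gamma$, the function $d_\bC$ is $o(1)$ and its tangential gradient is $o(1/|x|)$. So $\nu_\Gamma=\nabla d_\bC+o(1/|x|)$ there. Let $x$ be a distant point with $|d_\bC(x)|\le K$, and let $y$ be its nearest point on $\Gamma$. Then $|d(x)|\le K+1$, and $x$ is within $o(1/|x|)$ of $\tilde x=y+d(x)\nabla d_\bC(y)$. We have $d_\bC(\tilde x)=d_\bC(y)+d(x)$ and $\nabla d_\bC(\tilde x)=\nabla d_\bC(y)$, while $\nabla d(x)=\nu_\Gamma(y)$. Hence $d-d_\bC=o(1)$ and $\nabla(d-d_\bC)=o(1/|x|)$ at $x$. The first assertion now follows from \eqref{e:psid}.

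Since $\Gamma$ lies within bounded distance of $\bC$, the function $u$ has the sign of $d_\bC$ where $|d_\bC|$ is large. The second assertion follows from Lemma \ref{l:pos}.
\end{proof}

We now apply the method of moving planes \cite{GNN}. Let $x_1$ be the first coordinate of $x'$. For $\lambda\ge0$, let $x^\lambda$ be the reflection of $x$ in $\{x_1=\lambda\}$, and put $w_\lambda(x)=u(x)-u(x^\lambda)$ on $\{x_1\ge\lambda\}$. We will use the identity
\begin{equation}\label{e:refl}
d_\bC(x)-d_\bC(x^\lambda)=\frac{4a_1\lambda(x_1-\lambda)}{|x'|+|(x^\lambda)'|}\ge\frac{2a_1\lambda(x_1-\lambda)}{|x|}\qquad\text{for }x_1>\lambda .
\end{equation}

\begin{lemma}\label{l:far}
For each $\lambda_0>0$ there is $R(\lambda_0)$ with the following property. If $x_1>\lambda\ge\lambda_0$, $|x|\ge R(\lambda_0)$, $u(x)<1/\sqrt3$ and $u(x^\lambda)>-1/\sqrt3$, then $w_\lambda(x)>0$.
\end{lemma}

\begin{proof}
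By Lemma \ref{l:slab}, there is $K$, depending only on $u$, such that $d_\bC(x)\le K$ and $d_\bC(x^\lambda)\ge-K$. By \eqref{e:refl}, both points lie in $\{|d_\bC|\le K\}$. They have the same component $x''$, and $|x''|\ge c|x|$ if $|x|$ is large.

Keeping $x''$ fixed, join $x'$ to $(x^\lambda)'$ by a radial segment followed by a shortest arc on a sphere centered at $0\in\R^{p+1}$. This is possible because $p\ge1$. The path stays in $\{|d_\bC|\le K\}\setminus B_{c|x|}$ and has length at most $C(x_1-\lambda)$. By Lemma \ref{l:slab} and \eqref{e:refl},
\[
\psi(x)-\psi(x^\lambda)\ge\big(2a_1\lambda_0-o(1)\big)\frac{x_1-\lambda}{|x|}
\]
as $|x|\to\infty$, uniformly in $\lambda\ge\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sym}]
\step1 We show that if $\lambda\ge\lambda_0$ and $w_\lambda$ is negative somewhere, then $w_\lambda$ has a negative minimum in $B_{R(\lambda_0)}$.

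By Lemma \ref{l:slab} and \eqref{e:refl}, $\liminf_{x\to\infty}w_\lambda\ge0$. Also $w_\lambda=0$ on $\{x_1=\lambda\}$. So a negative infimum is attained at an interior point $x$. There $u(x)<u(x^\lambda)$ and
\[
0\le\Delta w_\lambda(x)=W'(u(x))-W'(u(x^\lambda)).
\]
Since $W'$ is strictly increasing on $[-1,-1/\sqrt3]$ and on $[1/\sqrt3,1]$, we must have $u(x)<1/\sqrt3$ and $u(x^\lambda)>-1/\sqrt3$. Lemma \ref{l:far} gives $|x|<R(\lambda_0)$.

\step2 We show that if $\lambda>0$ and $w_\lambda\ge0$, then $w_\lambda>0$ in $\{x_1>\lambda\}$ and $\partial_1w_\lambda=2\partial_1u>0$ on $\{x_1=\lambda\}$.

If $w_\lambda\equiv0$, a distant point of $\Gamma\cap\{x_1>\lambda\}$ contradicts Lemma \ref{l:far}. As $w_\lambda$ solves a linear equation with bounded coefficients, the claim follows from the strong maximum principle and Hopf's lemma.

\step3 We move the plane to the origin.

By Step 1, $w_\lambda\ge0$ for $\lambda\ge\max\{1,R(1)\}$. Let $\Lambda$ be the infimum of those $\lambda>0$ for which $w_{\lambda'}\ge0$ whenever $\lambda'\ge\lambda$. Then $w_\Lambda\ge0$.

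Suppose that $\Lambda>0$. There are $\lambda_k\uparrow\Lambda$ for which $w_{\lambda_k}$ is negative somewhere. By Step 1 with $\lambda_0=\Lambda/2$, their minimum points subconverge to a point of $\{x_1\ge\Lambda\}$ at which $w_\Lambda\le0$ and $\nabla w_\Lambda=0$. This contradicts Step 2. So $\Lambda=0$. In particular $w_0\ge0$, and $\partial_1u>0$ in $\{x_1>0\}$.

The same argument applies to every unit direction in $\R^{p+1}$, including the opposite one. Hence $u$ is invariant under all reflections in $O(p+1)$, and has positive derivative in $|x'|$ where $x'\ne0$. Applying this to $-u$, with the two factors exchanged, completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:R4}]
Suppose first that there are entire solutions $u_j$ with $\Theta(u_j)>\pi/2$ and $\Theta(u_j)\to\pi/2$. Their blow-downs subconverge to a cone in $\mathcal V$ of density $\pi/2$. This cone is regular of multiplicity one by Lemma \ref{l:R4}, so the links converge smoothly by Allard's theorem. By \eqref{e:LS} they eventually have the same area as the limit link, a contradiction. Hence there is $\e>0$ such that $\Theta(u)<\pi/2+\e$ implies $\Theta(u)\le\pi/2$.

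For such $u$, Lemma \ref{l:R4} shows that the link of a blow-down is an embedded minimal surface in $\mathbb S^3$ of area $4\pi\Theta(u)\le2\pi^2$. If it has genus zero, it is a great sphere \cite{Alm}, and Theorem \ref{t:known}(c) applies. A minimal surface of positive genus has area at least $2\pi^2$, with equality only for the Clifford torus \cite[Theorem B]{MN}. In that case Theorem \ref{t:sym} applies after a rotation.
\end{proof}

Recall that a \emph{saddle solution} in $\R^{p+1}\times\R^{p+1}$ is an entire solution that depends only on $|x'|$ and $|x''|$, is odd under their exchange, and is positive where $|x'|>|x''|$. There is exactly one \cite{CT1,Ca}.

\begin{corollary}\label{c:saddle}
Let $u$ be as in Theorem \ref{t:sym}, and suppose that $u\circ S=-u$ for some rigid motion $S$. Then $p=q$, and $u$ is the saddle solution up to translation and sign.
\end{corollary}

\begin{proof}
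Normalize $u$ as in Theorem \ref{t:sym}. The motion $S$ fixes the only critical point, so it is linear. It preserves $\Gamma$, hence $\bC$, and it exchanges the two sides of $\bC$. On each side, the points of $\mathbb S^n$ farthest from $\bC$ form the unit sphere of one factor. So $S$ exchanges the factors, $p=q$, and $U$ is odd under the exchange of its variables. By monotonicity, $u>0$ where $|x'|>|x''|$.
\end{proof}

\section{Appendix}

We prove the two standard consequences of the maximum principle used above.

\begin{lemma}\label{l:mp}
Let $\Omega\subset\R^{n+1}$ be open, $x_0\in\Omega$, $\Omega_\rho=\Omega\cap B_\rho(x_0)$ and $M\ge1$. Let $\mathcal M=\Delta+b\cdot\nabla+c$, with $|b|\le M$ and $c$ bounded. Let $V,f\in C^2(\Omega_\rho)\cap C(\overline{\Omega_\rho})$, with $V>0$ on $\overline{\Omega_\rho}$. Suppose that for some $a,a'\ge0$,
\[
\mathcal MV\le-V/M,\quad|\nabla V|\le MV,\quad\mathcal Mf\ge-aV,\quad f\le a'V\qquad\text{in }\Omega_\rho,
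\]
and that $f\le aV$ on $\partial\Omega\cap B_\rho(x_0)$. Then
\[
f(x_0)\le C(a+a'e^{-\gamma\rho})V(x_0),
\]
where $C,\gamma>0$ depend only on $n$ and $M$.
\end{lemma}

\begin{proof}
Let $Y=\exp\big(\gamma(\sqrt{1+|x-x_0|^2}-\rho)\big)$. For small $\gamma$,
\[
\mathcal M(VY)\le\big(-M^{-1}+3M\gamma+(n+1)\gamma+\gamma^2\big)VY\le0 .
\]
Thus $w=f-MaV-a'VY$ satisfies $\mathcal Mw\ge0$ in $\Omega_\rho$ and $w\le0$ on $\partial\Omega_\rho$. If $w/V$ had a positive maximum $m$, then at the maximum point $\mathcal Mw\le m\,\mathcal MV<0$. Hence $w\le0$.
\end{proof}

\begin{lemma}\label{l:pos}
If a solution of \eqref{e:AC} is positive on $\overline{B_L(x_0)}$, then $u(x_0)^2\ge1-\lambda_1L^{-2}$, where $\lambda_1$ is the first Dirichlet eigenvalue of the unit ball.
\end{lemma}

\begin{proof}
Let $\varphi$ be the first Dirichlet eigenfunction of $B_L(x_0)$, with $\max\varphi=\varphi(x_0)=1$. Let $m$ be the largest number with $m\varphi\le u$. Equality holds at an interior point, and there $0\le\Delta(u-m\varphi)=u(u^2-1+\lambda_1L^{-2})$. At that point $u\le m$, so $m^2\ge1-\lambda_1L^{-2}$. Finally, $u(x_0)\ge m$.
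\end{proof}

\begin{thebibliography}{99}

\bibitem{AKR} O. Agudelo, M. Kowalczyk and M. Rizzi, \emph{Doubling construction for $O(m)\times O(n)$-invariant solutions to the Allen--Cahn equation}, arXiv:1911.10881.

\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).

\bibitem{Alm} F. J. Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. 84 (1966).

\bibitem{Ca} X. Cabr\'e, \emph{Uniqueness and stability of saddle-shaped solutions to the Allen--Cahn equation}, J. Math. Pures Appl. 98 (2012).

\bibitem{CT1} X. Cabr\'e and J. Terra, \emph{Saddle-shaped solutions of bistable diffusion equations in all of $\R^{2m}$}, J. Eur. Math. Soc. 11 (2009).

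\bibitem{CT2} X. Cabr\'e and J. Terra, \emph{Qualitative properties of saddle-shaped solutions to bistable diffusion equations}, Comm. Partial Differential Equations 35 (2010).

\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020).

\bibitem{CoM} T. H. Colding and W. P. Minicozzi II, \emph{Quantitative uniqueness for mean curvature flow}, preprint (2025).

\bibitem{ESS} L. C. Evans, H. M. Soner and P. E. Souganidis, \emph{Phase transitions and generalized motion by mean curvature}, Comm. Pure Appl. Math. 45 (1992).

\bibitem{Fa} A. Farina, \emph{On the classification of entire solutions to the Allen--Cahn equation in any dimension}, arXiv:2611.01024.

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979).

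\bibitem{GMN} M. A. M. Guaraco, F. C. Marques and A. Neves, \emph{Multiplicity one and strictly stable Allen--Cahn minimal hypersurfaces}, arXiv:1912.08997.

\bibitem{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem{LL} S. Lee and T. Lee, \emph{Nodal set comparison for Allen--Cahn solutions with conical asymptotics}, arXiv:2601.05015.

\bibitem{LS} S. Lee and L. Sarnataro, \emph{A uniqueness theorem for Allen--Cahn global minimizers asymptotic to the Simons cone}, arXiv:2611.13435.

\bibitem{LWW} Y. Liu, K. Wang and J. Wei, \emph{Global minimizers of the Allen--Cahn equation in dimension $n\ge8$}, J. Math. Pures Appl. 108 (2017).

\bibitem{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014).

\bibitem{Ma} L. Mazet, \emph{Minimal hypersurfaces asymptotic to Simons cones}, J. Inst. Math. Jussieu 16 (2017).

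\bibitem{Mo1} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Mo2} L. Modica, \emph{Monotonicity of the energy for entire solutions of semilinear elliptic equations}, in Partial Differential Equations and the Calculus of Variations, Vol. II, Birkh\"auser, 1989.

\bibitem{PW} F. Pacard and J. Wei, \emph{Stable solutions of the Allen--Cahn equation in dimension 8 and minimal cones}, J. Funct. Anal. 264 (2013).

\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{Si2} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{SS} L. Simon and B. Solomon, \emph{Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$}, Invent. Math. 86 (1986).

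\bibitem{Wa} K. Wang, \emph{A new proof of Savin's theorem on Allen--Cahn equations}, J. Eur. Math. Soc. 19 (2017).

\bibitem{WW1} K. Wang and J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{WW2} K. Wang and J. Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019).

\end{thebibliography}

\end{document}
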